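\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb R}
\newcommand{\Ah}{\widehat A}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gt}{\mathbin{\widehat\otimes}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}

\begin{document}

\centerline{\bf Positive scalar curvature on foliations of class $C^1$}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
\subsection{}
A closed spin manifold of positive scalar curvature has vanishing $\Ah$-genus,
by the theorem of Lichnerowicz (see \cite{LM}). Now let $M$ be a closed manifold
with a smooth foliation whose tangent bundle $F$ and normal bundle $N$ are
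oriented, and assume only that the {\it leaves} have positive scalar curvature.
A. Connes \cite{Connes} proved that if $F$ is spin then
\begin{equation}\label{eqn-connes}
\langle \Ah(F)\cup\alpha(N),[M]\rangle=0
\end{equation}
for every polynomial $\alpha$ in the Pontrjagin classes. In particular
$\Ah(M)=0$. His proof pairs the index along the leaves with a ``transverse
fundamental class'', which was later constructed in $KK$-theory by Hilsum and
Skandalis \cite{HS}. W. Zhang \cite{Zhang} found a proof by differential geometry,
and showed that $\Ah(M)=0$ also when $M$, in place of $F$, is spin. For
obstructions of Gromov--Lawson and Llarull type see \cite{Zhang}, \cite{BH},
\cite{SWZ}.

\subsection{}
The hypothesis of these theorems involves no derivative transverse to the leaves.
The bundle $N$ in (\ref{eqn-connes}) is defined as soon as the holonomy is of
class $C^1$. The arguments of Connes and Zhang need more: they lift the foliation
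to the bundle of metrics on $N$ and then differentiate the holonomy of the lifted
foliation. This leaves the problem of deciding whether (\ref{eqn-connes}) holds
in class $C^1$.

For characteristic classes of foliations, the second derivative matters a great
deal. In codimension $q$ and class $C^2$, Bott's theorem \cite{Bott} says that the
rational Pontrjagin ring of $N$ vanishes above degree $2q$. In class $C^1$,
T. Tsuboi \cite{Tsuboi} proved that the map $B\Gamma^1_q\to BO(q)$ which classifies
the normal bundle is a homotopy equivalence. So Bott's relations all disappear,
together with the secondary classes, and questions about $C^1$ foliations cannot
be answered by approximating them with smooth ones. In Theorem \ref{thm-main} we
show that the relations of Connes survive.

\subsection*{Theorem}
{\it Let $M$ be a closed manifold with a foliation which has smooth leaves and
holonomy of class $C^1$. Suppose that $F$ and $N$ are oriented and that either $F$
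or $M$ is spin. If the leaves carry a metric of positive scalar curvature, then
{\rm(\ref{eqn-connes})} holds for every polynomial $\alpha$ in the Pontrjagin
classes and the Euler class.}

\medskip\noindent
The metric and its derivatives along the leaves are only required to be
continuous. Theorem \ref{thm-main} also allows coefficients in a vector bundle.
In \S\ref{sec-applications} we deduce a form of Llarull's inequality, the absence
of such foliations on tori, and a vanishing theorem for flat bundles with
structure group $\operatorname{Diff}^1$. The last of these involves characteristic
numbers which can be nonzero in class $C^1$ although they are always zero in
class $C^2$.

\subsection{}
We outline the argument. We use Connes' bundle $W\to M$ of metrics on $N$.
As in \cite{Zhang}, we take a Dirac operator on a large disk bundle in $W$, shrink
its transverse and vertical parts, add Clifford multiplication by the radial
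vector field, and close up by doubling. In our situation the lifted foliation is
merely continuous, so the operator has continuous coefficients. It has no
Lichnerowicz formula, and there are no curvature terms to be estimated.

Instead, we compare the operator near each plaque with a model which is invariant
under transverse translations (\S\ref{sec-model}). The model splits exactly into a
leafwise part and a part which can be treated by Fourier transform. The difference
between the two operators has two sources. One is the oscillation of continuous
coefficients across a thin slab. The other is a triangular term, which carries
transverse directions into vertical and leafwise ones; in the smooth theory it
contains the second derivative of the holonomy. We need only that it be bounded,
since rescaling then makes it negligible. The local estimates are joined using a
partition of unity. Its gradient along the leaves is not small, but it enters both
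sides of the estimate in the same way and almost cancels (\S\ref{sec-estimate}).

\subsection{}
We do not settle the case in which the holonomy is only continuous, or only
Lipschitz. There (\ref{eqn-connes}) still makes sense, using the rational
Pontrjagin classes of the normal microbundle, but our construction of $W$ is not
available.

\section{Foliations with $C^1$ holonomy}\label{sec-foliations}
\subsection{}\label{subsec-def}
For $k=0,1$, a function of $(x,y)\in\R^p\times\R^q$ is {\it of class
$C^{\infty,k}$} if it and all its derivatives with respect to $x$ are of class
$C^k$ in $(x,y)$. Let $M$ be a closed topological manifold. A {\it foliation with
$C^1$ holonomy} on $M$ is given by an atlas whose transition maps are locally of
the form
\[ (x,y)\mapsto (x'(x,y),\,y'(y)), \]
with $x'$ of class $C^{\infty,0}$ and $y'$ of class $C^1$. The matrices
$\partial x'/\partial x$ and $\partial y'/\partial y$ define vector bundles $F$
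and $N$ of class $C^{\infty,0}$. Unless otherwise stated both are oriented, and $M$
is oriented accordingly. The {\it Bott connection} is the connection on $N$, along
the leaves, for which the frames $\partial/\partial y$ are parallel.

Let $g$ be a metric on $F$, and let $E$ be a Hermitian vector bundle with a unitary
connection along the leaves, all of class $C^{\infty,0}$. Write $s$ for the scalar
curvature of the leaves, and
\[ \mathcal R^E=\sum_{i<j}c(e_i)c(e_j)\otimes R^E(e_i,e_j) \]
for the usual Hermitian endomorphism of $S(F)\otimes E$. Here $e_1,\dots,e_p$ is
an orthonormal frame of $F$, the spinor bundle $S(F)$ is defined locally, and $c$
is Clifford multiplication.

\begin{thm}\label{thm-main}
Suppose that $F$ or $F\oplus N$ is spin, and that $\frac14s+\mathcal R^E$ is
positive definite at every point. Then for every $\alpha\in H^*(BSO(q);\mathbb Q)$,
\[ \langle\Ah(F)\,\ch(E)\,\alpha(N),[M]\rangle=0. \]
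\end{thm}
\noindent
The proof is completed in \S\ref{sec-proof}. We begin by improving the regularity
of everything except the holonomy and the connections.

\begin{lem}\label{lem-smoothing}
The foliation has a compatible atlas of class $C^{\infty,1}$. With respect to
such an atlas, every vector bundle of class $C^{\infty,0}$ is isomorphic to one of
class $C^{\infty,1}$. A section of class $C^{\infty,0}$ of such a bundle may be
approximated uniformly, with any finite number of derivatives along the leaves, by
sections of class $C^{\infty,1}$.
\end{lem}

\subsection{Proof}
Let $O\subset M$ be an open set with an atlas of class $C^{\infty,1}$. By a
partition of unity and convolution in $y$, a function of class $C^{\infty,0}$ on
$O$ may be approximated by one of class $C^{\infty,1}$. The error and all its
leafwise derivatives may be made to decay as rapidly as we like toward the frontier
of $O$. The same applies to sections. A vector bundle is the image of a Hermitian
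projection in a trivial bundle, and we smooth it by approximating this projection
and taking a spectral projection of the result.

To construct the atlas, take a finite cover by charts and suppose that the union
$O$ of the first few has been dealt with. Let $(x,y)$ be the next chart, with domain
$O'$. On $O\cap O'$ the function $y$ is already of class $C^{\infty,1}$. Replace $x$
there by an approximation $x'$ as above, and set $x'=x$ on $O'-O$. If the
approximation is fine enough then $x'$ is of class $C^{\infty,0}$ and $(x',y)$ is
again a chart. The transition maps from the charts of $O$ to this one are of class
$C^{\infty,1}$ with invertible Jacobian, so their inverses are also of class
$C^{\infty,1}$. \qed

\subsection{}\label{subsec-reductions}
We may therefore assume that the atlas, the metric $g$, the bundle $N$ and the
Hermitian bundle $E$ are of class $C^{\infty,1}$. In frames of that class, the
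Levi-Civita connection, the Bott connection and the connection on $E$ have
coefficients of class $C^{\infty,0}$. (The frames $\partial/\partial y$ need not be
of class $C^{\infty,1}$ for the new structure on $N$.) Fix $\kappa>0$ with
\begin{equation}\label{eqn-kappa}
\tfrac14s+\mathcal R^E\ge\kappa.
\end{equation}

We may also assume that $p$ and $q$ are even and that $q\ge2$. Indeed, the theorem
is trivial if $p+q$ is odd, and is classical if $q=0$. If $p$ and $q$ are both odd,
multiply $M$ by a 2-torus foliated by circles, and tensor $E$ with a line bundle of
degree one on the torus. This line bundle is flat along the leaves, so
(\ref{eqn-kappa}) is preserved, and the characteristic number changes at most by a
sign.

\section{Dirac operators with continuous coefficients}\label{sec-dirac}
\subsection{}
By {\it Dirac data} on a $C^1$ manifold we mean the following:
\begin{enumerate}
\item a continuous Riemannian metric and a continuous positive density;
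\item a $\mathbb Z/2$-graded Hermitian bundle $\cS$ of class $C^1$, with a
continuous Clifford multiplication $c$, which is odd and skew-Hermitian;
\item a connection $\nabla$ on $\cS$ with continuous coefficients, which preserves
the grading.
\end{enumerate}
No compatibility of $\nabla$ with the metrics or with $c$ is required. Set
$D=\sum c(e_i)\nabla_{e_i}$, summed over an orthonormal frame. A {\it potential} is
a continuous odd Hermitian endomorphism $\Phi$ of $\cS$ which anticommutes with
every $c(e)$. Sections $u$ will be of class $C^1$ with compact support, and $\|u\|$
denotes the $L^2$ norm.

The next lemma is a form of the IMS localization formula \cite{Simon}.

\begin{lem}\label{lem-IMS}
Let $P=D+\Phi$. Let $\{\chi_j\}$ be finitely many real $C^1$ functions with
$\sum\chi_j^2=1$, and set $a=\sum|d\chi_j|^2$. Then, at every point,
\[ \sum_j|P(\chi_ju)|^2=|Pu|^2+a|u|^2,\qquad
   \sum_j|\nabla(\chi_ju)|^2=|\nabla u|^2+a|u|^2. \]
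\end{lem}

\subsection{Proof}
We have $P(\chi_ju)=\chi_jPu+c(d\chi_j)u$ and
$\nabla(\chi_ju)=\chi_j\nabla u+d\chi_j\otimes u$. In each case the second term has
norm $|d\chi_j||u|$. The cross terms add up to zero because
$\sum\chi_jd\chi_j=0$. \qed

\begin{lem}\label{lem-large}
Let $J$ be a potential with $J^2=1$, defined near a compact set $K$. For all
sufficiently large $\Lambda$ and all $u$ supported in $K$,
\[ \|(D+\Lambda J)u\|^2\ge\tfrac12\|\nabla u\|^2+\tfrac12\Lambda^2\|u\|^2. \]
\end{lem}

\subsection{Proof}
Near a point of $K$ choose $C^1$ coordinates and a unitary $C^1$ frame. Freeze the
metric, the density, $c$ and $J$ at this point, and replace $\nabla$ by $d$. By
Fourier transform, the resulting operator $P'$ satisfies
$\|P'u\|^2=\|du\|^2+\Lambda^2\|u\|^2$. Given $\beta>0$, on a small enough
neighborhood we have
\[ |(D+\Lambda J-P')u|\le\beta(|du|+\Lambda|u|)+C|u|, \]
with $C$ independent of $\Lambda$. So for $\Lambda$ large, the assertion holds with
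$\frac34$ in place of $\frac12$ for sections supported in a small neighborhood.
Cover $K$ by finitely many of these. By Lemma \ref{lem-IMS},
\[ \|(D+\Lambda J)u\|^2\ge\tfrac34\|\nabla u\|^2
   +(\tfrac34\Lambda^2-\tfrac14\sup a)\|u\|^2, \]
and $a$ does not depend on $\Lambda$. \qed

\section{The model operator}\label{sec-model}
\subsection{}\label{subsec-X}
Let $G=GL_q^+(\R)\times\R^k$ and $X=G/SO(q)$, where $k\in\{0,1\}$ is chosen so that
$X$ has even dimension. With its standard invariant metric $g_X$, the space $X$ is
a simply connected symmetric space of nonpositive curvature. A point $h\in X$
determines an inner product on $\R^q$, which we also call $h$. Thus the homogeneous
Euclidean bundle $\cN=G\times_{SO(q)}\R^q$ is identified with $X\times\R^q$. Write
$m(h)\,dy$ for the volume form of $h$. Since $G$ multiplies $m$ by a character, the
1-form $d\log m$ is invariant.

Fix a finite dimensional unitary representation $\lambda$ of $Spin(q)$ on which
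$-1$ acts as a scalar. Form the bundle
\[ \Sigma=\big(S(\cN)\otimes\lambda(\cN)\big)\gt\textstyle\bigwedge T^*_{\mathbb C}X, \]
where $\gt$ is the graded tensor product and $\lambda(\cN)$ is placed in even degree.
It is homogeneous under the double cover of $G$ and has a canonical invariant
unitary connection. It carries a Clifford multiplication $c$ by $\cN\oplus TX$, in
which $e\in TX$ acts by $e\wedge{}-i_e$. It also carries the Hermitian operators
$\hat c(e)=e\wedge{}+i_e$, which anticommute with $c$ and satisfy
$\hat c(e)^2=|e|^2$. Both $c$ and $\hat c$ are parallel.

\subsection{}\label{subsec-model}
Let $U$ be a plaque of the foliation, diffeomorphic to a ball, and let
$0<\tau,\epsilon\le1$. The {\it model data} on $U\times\R^q\times X$ consist of the
metric and density
\[ g\oplus\epsilon^{-2}h\oplus\tau^{-2}g_X,\qquad
   m(h)\,d\mathrm{vol}_g\,dy\,d\mathrm{vol}_X, \]
the bundle $(S(F)\otimes E)|_U\gt\Sigma$, and the connection $\nabla^0$ obtained by
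adding $\frac12d\log m$ to the product connection, which is trivial along $\R^q$.
Let $D^0$ be the resulting Dirac operator. These data are smooth.

\begin{prop}\label{prop-model}
There is a constant $C_0$, depending only on $p,q$ and $\lambda$, such that for any
potential $\Phi$ of class $C^1$,
\begin{align*}
\|(D^0+\Phi)u\|^2\ge{}&(1-C_0\tau)\|\nabla^0u\|^2+(\kappa-C_0\tau)\|u\|^2\\
&+\|\Phi u\|^2-C_0\int|\nabla^0\Phi|\,|u|^2.
\end{align*}
\end{prop}

\subsection{Proof}
We may assume that $u$ is smooth. Replacing $u$ by $m^{1/2}u$ removes $m$ from the
density and $\frac12d\log m$ from the connection. Then
\[ D^0=D_U+\tau D_X+\epsilon D_y, \]
where $D_U$ and $D_X$ are the Dirac operators of the factors $U$ and $X$, and $D_y$
has constant coefficients in $y$ for each fixed $h$. All three are formally
self-adjoint. Since $\Phi$ anticommutes with $c$, we have
$D^0\Phi+\Phi D^0=\sum c(e_i)\nabla^0_{e_i}\Phi$. So it is enough to treat $\Phi=0$.

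The operators $D_U$ and $B=\tau D_X+\epsilon D_y$ act in separate variables on the
two factors of a graded tensor product, so they anticommute. By the Lichnerowicz
formula on $U$ and (\ref{eqn-kappa}),
\begin{equation}\label{eqn-split}
\|D^0u\|^2=\|D_Uu\|^2+\|Bu\|^2\ge\|\nabla_Uu\|^2+\kappa\|u\|^2+\|Bu\|^2.
\end{equation}
Under Fourier transform in $y$, the operator $B$ becomes
$B_\xi=\tau D_X+i\epsilon\,c(\xi^\sharp)$. Here $\xi\in(\R^q)^*$, and $\xi^\sharp$ is
the section of $\cN$ which is dual to $\xi$ with respect to $h$. Then
\[ B_\xi^2=\tau^2D_X^2+\epsilon^2|\xi|_h^2
   +i\tau\epsilon\sum_lc(e_l)\,c(\nabla_{e_l}\xi^\sharp), \]
where $\{e_l\}$ is orthonormal for $g_X$. At the base point of $X$ we have
$|\nabla\xi^\sharp|\le C|\xi|_h$, because $\nabla\xi^\sharp$ is linear in $\xi$. By
homogeneity the same bound holds at every point. Likewise $D_X^2-\nabla_X^*\nabla_X$
is an invariant endomorphism of $\Sigma$, hence bounded. Using
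$2\epsilon|\xi|_h\le1+\epsilon^2|\xi|_h^2$ we find
\[ B_\xi^2\ge\tau^2\nabla_X^*\nabla_X+(1-C_0\tau)\,\epsilon^2|\xi|_h^2-C_0\tau. \]
Integrate over $\xi$ and substitute in (\ref{eqn-split}). \qed

\section{The bundle of metrics}\label{sec-W}
\subsection{}\label{subsec-W}
Let $\pi:W\to M$ be the bundle with fiber $X$ associated to the oriented frame
bundle of $N$. By \S\ref{subsec-reductions} it is a $C^1$ manifold. Let $V$ be its
vertical tangent bundle, with the metric $g_X$. The bundle $\pi^*N$ restricts to $\cN$
on each fiber, and so has a tautological metric $h$. We omit $\pi^*$ from the
notation.

If $F$ is spin, take $\lambda$ with $\lambda(-1)=-1$, so that $\Sigma$ is
homogeneous under $G$ itself. Otherwise $F\oplus N$ is spin, and we take $\lambda$
with $\lambda(-1)=1$. The frame bundle of the pair $(F,N)$ then lifts to
$(Spin(p)\times\widetilde{GL}{}_q^+(\R))/\{\pm1\}$, where the tilde denotes the double
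cover. In either case we obtain on $W$ a Hermitian bundle of class $C^1$,
\[ \cS=\big(S(F)\otimes E\big)\gt\big(S(N)\otimes\lambda(N)\big)
   \gt\textstyle\bigwedge V^*_{\mathbb C}, \]
with a Clifford multiplication $c$ by $F\oplus N\oplus V$, and with operators
$\hat c(e)$ for $e\in V$.

\subsection{}\label{subsec-data}
The Bott connection lifts $F$ to a continuous subbundle of $TW$. Choose a
continuous complement to $F\oplus V$, and identify it with $N$. We define Dirac
data on $W$ as follows. The metric on $TW=F\oplus N\oplus V$ is
\[ g\oplus\epsilon^{-2}h\oplus\tau^{-2}g_X, \]
and the density is the volume of $g\oplus h\oplus g_X$. In the direction of $F$,
the connection $\nabla$ is induced by the Levi-Civita connection, the Bott connection
and the connection on $E$. In the direction of $V$ it is the canonical connection of
$\Sigma$ plus $\frac12d\log m$. In the direction of $N$ it is the restriction of any
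fixed continuous connection which preserves the grading. Let $D$ be the Dirac
operator.

\subsection{}\label{subsec-potential}
A metric on $N$ of class $C^{\infty,1}$ gives a section $o:M\to W$ (we take its
component in $\R^k$ to be zero). Using the exponential map of the fiber, define
\[ v(w)=-\exp_w^{-1}\big(o(\pi(w))\big)\in V_w,\qquad r=|v|. \]
Then $v$ is of class $C^1$, and $r$ is the distance to $o$ in the fiber.

Given $R\ge1$ and $\Lambda\ge2$, choose a $C^1$ function $\varphi$ on $[0,\infty)$
such that
\begin{equation}\label{eqn-phi}
\begin{gathered}
\varphi(r)=r/R\ \text{ for } r\le R,\qquad \varphi(r)=\Lambda\ \text{ for } r\ge2R,\\
0\le\varphi'\le2\varphi^2/R\ \text{ for } r\ge R.
\end{gathered}
\end{equation}
This is possible for every $\Lambda$: the last condition only asks that
$1/\varphi$ descend from $1$ to $1/\Lambda$ with slope between $-2/R$ and $0$. Set
\[ \Phi=\frac{\varphi(r)}{r}\,\hat c(v),\qquad P=D+\Phi. \]
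Then $\Phi$ is a potential of class $C^1$ with $\Phi^2=\varphi^2$.

\section{The main estimate}\label{sec-estimate}

\begin{prop}\label{prop-estimate}
There exist $\tau$, $R$ and $\epsilon$ such that for every $\Lambda\ge2$ and every
$u$ supported in $\{r<3R\}$,
\[ \|Pu\|^2\ge\tfrac12\|\nabla u\|^2+\tfrac\kappa2\|u\|^2+\tfrac12\|\Phi u\|^2. \]
\end{prop}
\noindent
The proof occupies the rest of this section. None of the choices made in it will
depend on $\Lambda$.

\subsection{}\label{subsec-eta}
Choose finitely many $C^1$ functions $\chi_i$ on $M$ with $\sum\chi_i^2=1$, each
supported in a foliation chart $U_i\times Y_i$ which is a product of balls. Let
$K_i\subset U_i$ be the projection of the support of $\chi_i$. Write $d_F$ for the
differential along the leaves, and set $A=1+\sup\sum|d_F\chi_i|^2$. Fix $\eta>0$ with
\[ \eta\le\tfrac12,\qquad \eta(A+1)\le\tfrac\kappa2. \]

Fix $i$ and a point $y_0\in Y_i$. Over $U_i\times Y_i$ choose an oriented
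orthonormal frame of $F$, a unitary frame of $E$, and an oriented frame of $N$, all of
class $C^{\infty,1}$. After multiplying the frame of $N$ by a smooth matrix function
of $x$, we may assume that it equals $\partial/\partial y$ on the plaque $y=y_0$. These
frames identify the part of $W$ over the chart with $U_i\times Y_i\times X$. They
also identify $\cS$ with the bundle of the model data for the plaque
$U=U_i\times\{y_0\}$. Both identifications are of class $C^1$. We compare the two sets
of data on the slab
\[ Q=\{\,x\in K_i,\ |y-y_0|\le\delta,\ r\le3R\,\}. \]

\begin{lem}\label{lem-Phi}
There is a constant $C_1$, independent of $i,y_0,\tau,R$ and $\Lambda$, with the
following property. If $\delta$ and $\epsilon$ are sufficiently small (depending on
$i,y_0$ and $R$), then on $Q$
\[ |\nabla^0\Phi|\le C_1(\tau+R^{-1})(1+\varphi^2). \]
\end{lem}

\subsection{Proof}
In the trivialization, $o$ is a $C^1$ map $U_i\times Y_i\to X$ and
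$v=-\exp_h^{-1}o(x,y)$. Since $X$ has nonpositive curvature, $\exp_h^{-1}$ does not
increase distances. So the derivatives of $v$ and of $r$ with respect to $x$ and $y$
are bounded by those of $o$.

On the plaque $y=y_0$, the derivative $\partial_xo$ is the covariant derivative of
$o$ for the Bott connection, which is bounded on $M$. By continuity it exceeds this
bound by at most $1$ on $Q$, if $\delta$ is small. The derivative with respect to $y$
carries a factor $\epsilon$ in the model metric, so it is at most $1$ on $Q$ if
$\epsilon$ is small. Along $X$, with respect to $g_X$, we have $|dr|=1$, while
$\nabla v$ is the Hessian of $r^2/2$. This is at most $C(1+r)$, as the curvature of
$X$ is bounded below. Thus in the model metric $|\nabla^0v|\le C(1+\tau r)$ and
$|dr|\le C$. Now
\[ \nabla^0\Phi=\frac\varphi r\,\hat c(\nabla^0v)
   +\Big(\varphi'-\frac\varphi r\Big)\,dr\otimes\hat c(v/r), \]
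where the last term is zero for $r\le R$. Hence
$|\nabla^0\Phi|\le C(\varphi/r+\tau\varphi+\varphi')$. By (\ref{eqn-phi}), both
$\varphi/r$ and $\varphi'$ are at most $2(1+\varphi^2)/R$. \qed

\subsection{}
By Proposition \ref{prop-model} and Lemma \ref{lem-Phi}, we may now fix $\tau$ small
and $R$ large, independently of $i$ and $y_0$, so that
\begin{equation}\label{eqn-modelest}
\|(D^0+\Phi)u\|^2\ge(1-\tfrac\eta2)\big(\|\nabla^0u\|^2+\|\Phi u\|^2\big)
+(\kappa-\tfrac\eta2)\|u\|^2
\end{equation}
for all $u$ supported in $Q$, whenever $\delta$ and $\epsilon$ are small enough.

\begin{lem}\label{lem-local}
For each $i$ and $y_0$ there are $\delta>0$ and $\epsilon_0>0$ such that for
$\epsilon\le\epsilon_0$ and $u$ supported in $Q$,
\[ \|Pu\|^2\ge(1-\eta)\big(\|\nabla u\|^2+\|\Phi u\|^2\big)+(\kappa-\eta)\|u\|^2. \]
\end{lem}

\subsection{Proof}
Use the chosen frames and the scalings to identify both tangent bundles
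isometrically with $\R^p\oplus\cN\oplus TX$. Then $\nabla u$ and $\nabla^0u$ are
sections of one bundle, and $Du$ and $D^0u$ are obtained from them by the same
Clifford contraction. We claim that on $Q$
\begin{equation}\label{eqn-compare}
|\nabla u-\nabla^0u|\le\beta\,(|\nabla^0u|+|u|),
\end{equation}
where $\beta\to0$ as $(\delta,\epsilon)\to(0,0)$. Recall that $\tau$ and $R$ are fixed,
so that $Q$ stays in a fixed compact set.

The components along $TX$ are equal.

The component along $\R^p$ of either connection involves only $u$ and its
derivatives with respect to $x$ and $h$, because the lift of $F$ is tangent to the sets
$y=\text{constant}$. The coefficients are continuous and do not depend on $\epsilon$.
The two sets of coefficients agree on $y=y_0$, where the frame of $N$ is parallel for
the Bott connection. So their difference tends to zero uniformly with $\delta$.

Finally, let $n\in\R^q$ be a unit vector for $h$. Its lift to the complement chosen
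in \S\ref{subsec-data} is $(n+n')\cdot\partial_y+Z$. Here $n'$ tends to zero uniformly
with $\delta$, and $Z$ is a bounded vector in the $x$ and $h$ directions. The
corresponding component of $\nabla u-\nabla^0u$ is
\[ \epsilon\,n'\cdot\partial_yu+\epsilon\,(\nabla^0_Zu+bu), \]
with $b$ bounded. The first term is a small multiple of $|\nabla^0u|$ when $\delta$ is
small, uniformly in $\epsilon$. The second is at most $C\epsilon(|\nabla^0u|+|u|)$.
This proves (\ref{eqn-compare}).

The two densities are independent of $\epsilon$ and agree on $y=y_0$, since there the
two splittings of the tangent bundle differ by a unipotent transformation. So their
ratio on $Q$ tends to $1$ as $\delta\to0$. The potential $\Phi$ is the same in $P$ and in
$D^0+\Phi$. The lemma now follows from (\ref{eqn-modelest}), (\ref{eqn-compare}) and
the inequality $|z+z'|^2\ge(1-\beta)|z|^2-\beta^{-1}|z'|^2$. \qed

\subsection{Proof of Proposition \ref{prop-estimate}}
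For each $i$, cover the projection to $Y_i$ of the support of $\chi_i$ by finitely
many of the balls $|y-y_0|<\delta$ of Lemma \ref{lem-local}. Choose smooth functions
$\psi_{ij}(y)$ supported in these balls, with $\sum_j\psi_{ij}^2=1$ near that
projection. Regard $\chi_{ij}=\chi_i\psi_{ij}$ as functions on $W$. Then
$\sum\chi_{ij}^2=1$.

Let $a=\sum|d\chi_{ij}|^2$. The derivatives along $V$ vanish. Since the $\psi_{ij}$
are constant on plaques, the derivatives along $F$ contribute exactly
$\sum|d_F\chi_i|^2$ to $a$. The derivatives along $N$ contribute $O(\epsilon^2)$ on
$\{r\le3R\}$. Fix $\epsilon$ so small that $a\le A$ on this set, and so that Lemma
\ref{lem-local} applies to each of the finitely many slabs. Apply that lemma to the
sections $\chi_{ij}u$ and add the results. By Lemma \ref{lem-IMS},
\[ \|Pu\|^2+\int a|u|^2\ge(1-\eta)\Big(\|\nabla u\|^2+\int a|u|^2+\|\Phi u\|^2\Big)
   +(\kappa-\eta)\|u\|^2. \]
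So the partition of unity costs at most $\eta A\|u\|^2$, and the proposition follows
from the choice of $\eta$ in \S\ref{subsec-eta}. \qed

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}
\subsection{The double}\label{subsec-double}
Fix $\tau,R,\epsilon$ as in Proposition \ref{prop-estimate}. The disk bundle
$W_0=\{r\le4R\}$ is a compact oriented $C^1$ manifold with boundary, of even
dimension. Give it a compatible smooth structure (\cite{Hirsch}, Chapter 2) and let
$\widehat W$ be its double.

For an oriented orthonormal frame $e_1,\dots,e_{2l}$ of $V$, the product
$\hat c(e_1)\cdots\hat c(e_{2l})$ is even, commutes with $c$, and anticommutes with
$\hat c(v)$. Its two eigenbundles give a splitting $\cS=\cS_0\oplus\cS_1$ into graded
Clifford modules. Where $r>0$ they are interchanged by the potential $J=\hat c(v/r)$,
which satisfies $J^2=1$.

Extend $\cS_0$ over $\widehat W$ in the usual way. That is, on the second copy of
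$W_0$ take $\cS_0$ with the opposite grading and with Clifford multiplication $-c$,
and glue along the boundary by Clifford multiplication with the unit normal. On
$W_0\cap\{r\ge R\}$, the map $J$ identifies $\cS_1$ with the module obtained from
$\cS_0$ by reversing the grading and the sign of $c$. Use this description to extend
$\cS_1$ and $J$ over the second copy. Extend the $C^1$ structure, the connection and the
density arbitrarily, keeping them unchanged near $\{r\le3R\}$. We obtain Dirac data on
$\widehat W$ which do not depend on $\Lambda$. Since $\Phi=\Lambda J$ for $r\ge2R$, the
potential $\Phi$ and the operator $P$ extend as well. In what follows, conditions on
$r$ refer to the first copy of $W_0$.

\begin{lem}\label{lem-index}
The Dirac operator of the graded Clifford module $\cS$ on $\widehat W$ has index
zero.
\end{lem}

\subsection{Proof}
Choose $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ is supported in
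$\{r<3R\}$ and equals $1$ near $\{r\le2R\}$. Apply Proposition \ref{prop-estimate} to
$\chi_1u$ and Lemma \ref{lem-large} to $\chi_2u$. For large $\Lambda$, Lemma
\ref{lem-IMS} gives
\[ \|Pu\|^2\ge\tfrac12\|\nabla u\|^2
   +\tfrac12\int(\kappa\chi_1^2+\Phi^2-a)\,|u|^2. \]
The function $a=|d\chi_1|^2+|d\chi_2|^2$ does not depend on $\Lambda$, and
$\Phi^2=\Lambda^2$ on the supports of $a$ and of $\chi_2$. So for $\Lambda$ large, the
operator $P$ is bounded below from the Sobolev space $H^1$ to $L^2$.

Give the graded bundle $\cS$ a smooth structure compatible with its $C^1$ structure,
and approximate the coefficients of $P$ uniformly by smooth ones. This is a small
perturbation in the norm of operators from $H^1$ to $L^2$. We obtain a smooth, odd,
elliptic operator which is still injective. Its two halves $\cS^\pm\to\cS^\mp$
therefore both have index $\le0$. Their symbols are homotopic to the two halves of
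Clifford multiplication, which are adjoint to each other up to sign. So the two
indices add up to zero, and both vanish. \qed

\subsection{Completion of the proof}
By the Atiyah--Singer theorem for Clifford modules (\cite{BGV}, \S4.1), the index in
Lemma \ref{lem-index} is $\langle\Ah(T\widehat W)\ch(\cS/S),[\widehat W]\rangle$, where
$\ch(\cS/S)$ is the relative Chern character. Locally on $W$, the bundle
$\bigwedge V^*_{\mathbb C}$ is the graded product of two copies of $S(V)$, with $c$
acting on the first and $\hat c$ on the second. So $\cS$ is the spinor bundle of
$F\oplus N\oplus V$ twisted by
\[ E\otimes\lambda(N)\otimes\big(S^+(V)-S^-(V)\big). \]
The two terms correspond to $\cS_0$ and $\cS_1$, and $J$ identifies them everywhere
on $\widehat W$ away from the section $o$. The Chern character of
$[S^+(V),S^-(V);\hat c(v)]$ is $\pm\Ah(V)^{-1}$ times the Thom class of $V$ (\cite{LM},
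Chapter III, \S12). This is an identity of rational characteristic classes, so it does
not need a spin structure on $V$. Integrating over the fibers of $W$, we conclude that
\begin{equation}\label{eqn-final}
\langle\Ah(F)\,\ch(E)\,\Ah(N)\,\ch\lambda(N),[M]\rangle=0.
\end{equation}

It remains to vary $\lambda$. The ring $H^*(BSO(q);\mathbb Q)$ consists of the
polynomials in $x_1,\dots,x_{q/2}$ which are invariant under the Weyl group. Any
invariant power series agrees, to any given order, with a Laurent polynomial in the
$e^{x_j}$. By averaging, this Laurent polynomial may be taken to be invariant, and it
is then a linear combination of characters of $SO(q)$. Since $\Ah(N)$ is invertible,
every class $\alpha(N)$ is therefore a linear combination of classes
$\Ah(N)\ch\lambda(N)$ with $\lambda(-1)=1$. The same holds with $\lambda(-1)=-1$: tensor
with a half-spin representation, whose Chern character is also invertible. So
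(\ref{eqn-final}) implies Theorem \ref{thm-main}. \qed

\section{Applications}\label{sec-applications}
\subsection{}
Throughout this section, foliations and their metrics are as in \S\ref{subsec-def}.
Taking $E$ trivial in Theorem \ref{thm-main} gives the theorem of the introduction.
The choice $\alpha=\Ah$ shows that $\Ah(M)=0$. Choosing $\alpha$ of top degree shows
that all the Euler and Pontrjagin numbers of $N$ vanish.

\begin{cor}\label{cor-llarull}
Suppose that $F$ or $F\oplus N$ is spin. Let $f:M\to S^{2m}$ be a map of class
$C^{\infty,0}$ to the unit sphere, which multiplies areas in the leaves by at most
$\rho$. If
\[ \langle\Ah(F)\,\alpha(N)\,f^*[S^{2m}],[M]\rangle\ne0 \]
for some $\alpha$, where $[S^{2m}]$ generates $H^{2m}(S^{2m};\mathbb Q)$, then
$\min s\le\rho\,p(p-1)$.
\end{cor}

\subsection{Proof}
Let $E^\pm$ be the pullbacks of the half-spin bundles of the sphere. Llarull's
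pointwise estimate \cite{Llarull} gives $\mathcal R^{E^\pm}\ge-\frac14\rho\,p(p-1)$. If
the conclusion failed, Theorem \ref{thm-main} would apply to both bundles. But
$\ch E^+-\ch E^-$ is a nonzero multiple of $f^*[S^{2m}]$. \qed

\begin{cor}
No foliation with $C^1$ holonomy on a torus $T^n$, oriented or not, carries a metric
of positive scalar curvature along the leaves.
\end{cor}

\subsection{Proof}
Pass to a double cover to orient $F$ and $N$. If $n$ is odd, multiply by a circle
transverse to the leaves. The bundle $F\oplus N$ is spin, being the tangent bundle of a
$C^1$ manifold homeomorphic to a torus. Approximate the identity by a map
$f_0:M\to T^n$ of class $C^{\infty,0}$. Pull back the covering $z\mapsto kz$ of $T^n$ to
a covering $M_k\to M$. The lift $M_k\to T^n$ of $f_0$ has degree one, and its derivative
along the leaves is $O(1/k)$. Compose it with a fixed smooth map $T^n\to S^n$ of degree
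one. Corollary \ref{cor-llarull} gives $\min s\le C/k^2$ for every $k$. \qed

\begin{cor}\label{cor-flat}
Let $B$ be a closed spin manifold of positive scalar curvature. Suppose that
$\pi_1(B)$ acts by orientation preserving $C^1$ diffeomorphisms on a closed oriented
$q$-manifold $Z$. Let $\varpi:M\to B$ be the associated flat bundle and $N$ its
vertical tangent bundle. Then for every $\alpha\in H^*(BSO(q);\mathbb Q)$,
\[ \langle\Ah(B)\cup\varpi_!\,\alpha(N),[B]\rangle=0. \]
\end{cor}

\subsection{Proof}
The horizontal foliation has $C^1$ holonomy and normal bundle $N$. Its tangent bundle
$\varpi^*TB$ is spin, and its leaves are Riemannian coverings of $B$. Apply Theorem
\ref{thm-main} and integrate over the fibers. \qed

\subsection{Example}
Take $Z=S^2$ and $\alpha=e^{2k+1}$ with $k\ge2$, where $e$ is the Euler class. For an
action of class $C^2$, Bott's theorem gives $e^4=p_1^2=0$, so Corollary \ref{cor-flat}
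says nothing about this class. In class $C^1$, Tsuboi's theorem \cite{Tsuboi} implies
that the classifying space of the discrete group $\operatorname{Diff}^1_+(S^2)$ has
the same homology as that of the topological group. The latter is $BSO(3)$ by
\cite{Smale}, and there $\varpi_!\,e^{2k+1}=2p_1^k\ne0$. A multiple of any rational
homology class is represented by a closed spin manifold. So for every $k\ge2$ there is
a flat $C^1$ bundle over a closed spin $4k$-manifold with
$\langle e(N)^{2k+1},[M]\rangle\ne0$. Its horizontal foliation has a normal bundle
which no $C^2$ foliation can have, and by Theorem \ref{thm-main} its leaves carry no
metric of positive scalar curvature.

\end{document}
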